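\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{Tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Tc}{T_{\mathrm{c}}}
\newcommand{\gth}{\gamma_{\mathrm{th}}}
\newcommand{\cgth}{\check\gamma_{\mathrm{th}}}
\newcommand{\EB}{E^{\mathrm{B}}}
\newcommand{\EX}{E^{\mathrm{X}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{The Free Energy of the Charged Bose Gas below and at the Critical Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study bosons with Coulomb repulsion $\alpha/|x|$ in a uniform neutralizing background. After the thermodynamic limit, the density $\rho$ is sent to infinity, with a temperature $T$ that is at most of the order of the critical temperature $\Tc$ of the ideal gas.

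We determine the leading correction to the free energy of the ideal gas, uniformly in $T$. It was known at zero temperature and strictly above $\Tc$. For fixed $0<T/\Tc<1$ it equals $T(8\pi\alpha\rho_0)^{3/4}/(6\sqrt2\pi)$, where $\rho_0$ is the condensate density of the ideal gas, as Bogoliubov theory predicts. At $T=\Tc$ it equals $\alpha \Tc^2\ln(\rho^{1/3}/\alpha)/(24\pi)$. One formula covers these cases, the known ones, and the crossovers between them.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction and main results}

\subsection{Background and summary}

The charged Bose gas, or bosonic jellium, is a basic test case for Bogoliubov's theory of interacting bosons. In 1961 Foldy \cite{Foldy} used that theory to predict a ground state energy per volume proportional to $-\rho^{5/4}$ at high density. Conlon, Lieb and Yau \cite{CLY} proved a lower bound of this order. Foldy's constant was confirmed by the lower bound of Lieb and Solovej \cite{LS} and the upper bound of Solovej \cite{Sol}.

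Much of the physical interest of the model, which Schafroth \cite{Schafroth} proposed as a description of superconductivity, lies at positive temperature; see \cite{Fetter} for a perturbative study of the transition. The closest rigorous result is due to Seiringer \cite{Sei06}. He proved that strictly above the critical temperature $\Tc$ of the ideal gas, the leading correction to the free energy is the exchange energy. He also pointed out that this term diverges at $\Tc$ and that first order perturbation theory breaks down below it. To our knowledge, the correction has not been determined for $0<T\le\Tc$. More is known for dilute gases with short-range forces, both about the free energy \cite{Sei08,Yin,HHNST} and, recently, about condensation \cite{OAI}. Those results do not apply to the Coulomb interaction.

In this paper we find the correction for all $T\lesssim\Tc$. We build on an idea of Deuchert, Seiringer and Yngvason \cite{DSY}, who treated a dilute gas in a harmonic trap. There the condensate and the thermal cloud live on different scales, so the cloud remains nearly ideal, and a coercivity estimate for the bosonic relative entropy turns a bound on the free energy into control of the state. In jellium the two components fill the same volume, but they separate in momentum space. We use this separation and the coercivity estimate to show that the interacting gas has locally a condensate of almost constant density $\rho_0$. Bogoliubov's inequality, applied to a deformation of the low momentum modes, then gives a sharp lower bound on the charge fluctuations, and hence on the free energy.

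\subsection{Notation}

We write $a\lesssim b$ if $a\le Cb$ with a constant independent of the parameters, and $a\sim b$ if also $b\lesssim a$. We abbreviate $\int_p=(2\pi)^{-3}\int_{\R^3}\mathrm{d}p$ and $\check h(x)=\int_p h(p)e^{ip\cdot x}$. The positive part of $t$ is $t_+$, and $\{A,B\}=AB+BA$. The particles have mass $1/2$, Planck's and Boltzmann's constants $\hbar$ and $k_{\mathrm B}$ equal one, and $\beta=1/T$.

\subsection{The model}

Let $\Lambda=[0,L]^3$ and $\rho,\alpha>0$. On symmetric functions in $L^2(\Lambda^N)$ with Dirichlet boundary conditions we consider $H=-\sum_{i=1}^N\Delta_i+\alpha W$, where
\begin{equation}\label{eq:W}
W=\sum_{i<j}\frac1{|x_i-x_j|}-\rho\sum_{i}\int_\Lambda\frac{\mathrm{d}y}{|x_i-y|}+\frac{\rho^2}2\int_{\Lambda^2}\frac{\mathrm{d}x\dd y}{|x-y|}.
\end{equation}
The free energy per volume is
\begin{equation}
f=f(T,\rho,\alpha)=-\lim_{L\to\infty}\frac T{L^3}\ln\tr e^{-\beta H}.
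\end{equation}
Lieb and Narnhofer \cite{LN} proved that the limit exists, and that it is the same whether the trace is taken over the bosonic Fock space or over the sector $N=\rho L^3$; see also \cite[Section~2]{Sei06}. By scaling,
\begin{equation}\label{eq:scaling}
f(T,\rho,\alpha)=\rho^{5/3}f(T\rho^{-2/3},1,\alpha\rho^{-1/3}),
\end{equation}
so high density means $\alpha\rho^{-1/3}\to0$. For the canonical Gibbs state with $N=\rho L^3$ we define the averaged one-particle density matrix
\begin{equation}
\gamma_L(y)=L^{-3}\int_{\Lambda\cap(\Lambda-y)}\langle a_x^*a_{x+y}\rangle\dd x .
\end{equation}

\subsection{The ideal gas and the two corrections}

The ideal gas has critical temperature $\Tc=4\pi(\rho/\zeta(3/2))^{2/3}$ and condensate density $\rho_0=\rho(1-(T/\Tc)^{3/2})_+$. Its thermal cloud and its free energy are given by
\begin{equation}
\gth(p)=\frac1{e^{\beta(p^2-\mu)}-1},\qquad f_0=\mu\rho+T\int_p\ln\big(1-e^{-\beta(p^2-\mu)}\big),
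\end{equation}
where $\mu\le0$ is determined by $\int_p\gth=\rho-\rho_0$. Note that $\mu\rho_0=0$.

The first correction comes from the condensate. Let $\omega=(8\pi\alpha\rho_0)^{1/2}$ be its plasma frequency. For $\varepsilon>0$ and $E=(\varepsilon^2+\omega^2)^{1/2}$ put
\begin{equation}\label{eq:Phi}
\Phi_\omega(\varepsilon)=T\ln\frac{1-e^{-\beta E}}{1-e^{-\beta\varepsilon}}+\frac12\Big(E-\varepsilon-\frac{\omega^2}{2\varepsilon}\Big),\qquad \EB=\int_p\Phi_\omega(p^2).
\end{equation}
With $\nu_n=2\pi nT$, the product formula for $\sinh$ gives
\begin{equation}\label{eq:mats}
\Phi_\omega(\varepsilon)=\frac T2\sum_{n\in\mathbb Z}\ln\Big(1+\frac{\omega^2}{\nu_n^2+\varepsilon^2}\Big)-\frac{\omega^2}{4\varepsilon},\qquad
\varphi(z):=\frac{\coth(\beta\sqrt z/2)}{\sqrt z}=\sum_{n\in\mathbb Z}\frac{2T}{\nu_n^2+z}.
\end{equation}
The second correction is the exchange energy of the cloud, cut off at large distances:
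\begin{equation}\label{eq:EX}
\EX=\frac\alpha2\int_{|x|\le(\alpha T)^{-1/3}}\frac{\cgth(x)^2}{|x|}\dd x .
\end{equation}
Errors will be measured in units of
\begin{equation}
\cE=(T+\omega)\,\omega^{3/2}+\EX .
\end{equation}

\subsection{Momentum scales and heuristics}

Three momentum scales enter.
\begin{itemize}
\item A typical particle of the cloud has momentum $T^{1/2}$.
\item The condensate screens the Coulomb potential at momenta below $\omega^{1/2}$.
\item At $\Tc$ the ideal cloud has density response $T/(8|k|)$ for small $k$. It screens the potential $4\pi\alpha/k^2$ at momenta below $(\alpha T)^{1/3}$, which explains the cutoff in \eqref{eq:EX}.
\end{itemize}
For fixed $0<T/\Tc<1$, the second scale is smaller than the first by a factor $(\alpha\rho^{-1/3})^{1/4}$. The thermal particles with momenta $\lesssim\omega^{1/2}$ have density $\sim T\omega^{1/2}\ll\rho_0$. One therefore expects the cloud to act as part of the background, while the low modes form a Bogoliubov gas with condensate density $\rho_0$. There are about $\omega^{3/2}$ such modes per volume, and each changes the free energy by about $T$.

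\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\alpha\rho^{-1/3}\to0$, with $T>0$ varying in any way such that $T/\Tc$ is bounded. Then
\begin{equation}\label{eq:main}
f=f_0+\EB+\EX+o(\cE).
\end{equation}
In particular, at $T=\Tc$,
\begin{equation}\label{eq:crit}
f=f_0+\frac{\alpha\Tc^2}{24\pi}\ln\Big(\frac{\rho^{1/3}}\alpha\Big)(1+o(1)).
\end{equation}
If $T/\Tc$ stays in a compact subset of $(0,1)$, then
\begin{equation}\label{eq:below}
f=f_0+\frac{T(8\pi\alpha\rho_0)^{3/4}}{6\sqrt2\,\pi}\Big(1+O\big((\alpha\rho^{-1/3})^{1/12}\big)\Big),
\end{equation}
and for all $y\in\R^3$,
\begin{equation}\label{eq:pdm}
\limsup_{L\to\infty}\big|\gamma_L(y)-\rho_0-\cgth(y)\big|\lesssim\rho\,(\alpha\rho^{-1/3})^{3/8}\big(1+\rho^{1/3}|y|\big).
\end{equation}
\end{theorem}

\subsection{Remarks}\label{sec:remarks}

\textbf{1.} For fixed $\alpha$, the correction in \eqref{eq:below} is positive and of order $\rho^{17/12}$. It is larger than the correction at $\Tc$, of order $\rho^{4/3}\ln\rho$, and than the one above $\Tc$, of order $\rho^{4/3}$. Near the transition, $\EB$ and $\EX$ are comparable when $1-T/\Tc\sim\rho^{-1/9}(\ln\rho)^{4/3}$. Eq.~\eqref{eq:main} holds throughout this window.

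\textbf{2.} If $T/\Tc$ stays in a compact subset of $(1,\infty)$, then \cite[Theorem~2]{Sei06} states that
\begin{equation}\label{eq:sei}
f=f_0+\frac\alpha2\int_{\R^3}\frac{\cgth(x)^2}{|x|}\dd x+O\big(\alpha\rho^{4/3}(\alpha\rho^{-1/3})^{1/48}\big).
\end{equation}
We quote this case. Our proof covers all others, including $T/\Tc\to1$ from above.

\textbf{3.} For $T\ll\omega$ the second term in \eqref{eq:Phi} dominates the integral, and $\EB$ reduces to Foldy's negative expression. We do not use \cite{LS}. Since the ground state energy is at least the free energy, Section~\ref{sec:low} gives another proof of the lower bound in that paper. The term $\EB$ changes sign at $T\sim\omega$, which is why the error is stated in terms of $\cE$.

\textbf{4.} For fixed $\alpha$, Eq.~\eqref{eq:pdm} shows condensation with density $\rho_0$ up to distances $o(\rho^{-5/24})$, well beyond the screening length $\omega^{-1/2}\sim\rho^{-1/4}$. We neither prove nor assume long-range order as $|y|\to\infty$.

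\subsection{The proof strategy}\label{sec:strategy}

By \eqref{eq:scaling} we set $\rho=1$ and let $\alpha\to0$. It suffices to prove \eqref{eq:main} along sequences for which $T$ has a limit $T_*$, and we may pass to further subsequences. If $T_*>\Tc$, the claim follows from \eqref{eq:sei} and Lemma~\ref{lem:app}(a). \emph{We assume from now on that $0\le T_*\le\Tc$.} By Lemma~\ref{lem:app}(b),
\begin{equation}\label{eq:cases}
\omega\sim\alpha^{1/2}\ \text{ and }\ \EX=o(\cE)\quad\text{if }T_*<\Tc,\qquad\qquad \alpha=o(\EX)\quad\text{if }T_*=\Tc .
\end{equation}

The upper bound in Section~\ref{sec:upper} uses a thermal Bogoliubov state with an infrared cutoff. For the lower bound in Section~\ref{sec:lower} we pass to a torus and integrate over the coupling constant, which reduces the problem to a lower bound on the structure factor. Mermin \cite{Mermin} obtained bounds for the classical plasma from such an inequality for the structure factor. At low temperature, the moment sum rules familiar from \cite{Puff,MP} are enough. They involve the kinetic energy of all particles, however, and are far from sharp when $T\sim\Tc$.

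For higher temperatures we therefore replace the current operator in the sum rule by an operator that acts only on low momenta. Its double commutator with the interaction is no longer explicit, and we estimate it in three steps. The coercivity estimate of \cite{DSY} controls the momentum distribution (Lemma~\ref{lem:coer}). A local, second moment counterpart of that estimate shows that the cloud cannot be depleted (Lemma~\ref{lem:cloud}). Since the Coulomb energy fixes the total density, these two facts fix the local condensate density in mean square (Lemma~\ref{lem:order}).

Section~\ref{sec:pdm} proves \eqref{eq:pdm}. Appendix~\ref{sec:app} contains elementary facts about the ideal gas, $\EB$ and $\EX$.

\section{Proof of the upper bound}\label{sec:upper}

\subsection{The trial state}

Put $\tau=T+\omega$, $\kappa=(\alpha\tau)^{1/3}$ and $s=\max\{|\mu|,\kappa^2\}$. If $\omega>0$, then $s=\kappa^2$. Define
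\[
\varepsilon=p^2+s,\qquad b=\frac{\omega^2}{2\varepsilon},\qquad E=\sqrt{\varepsilon^2+\omega^2},\qquad\gamma_s=\frac1{e^{\beta\varepsilon}-1}.
\]
On a torus, consider the Gibbs state of $\sum_p[(\varepsilon+b)a_p^*a_p+\frac b2(a_p^*a_{-p}^*+a_pa_{-p})]$. It is quasi-free, and $\gamma=\langle a_p^*a_p\rangle$ and $\sigma=\langle a_pa_{-p}\rangle$ are given by
\begin{equation}
\gamma+\tfrac12=\tfrac12(\varepsilon+b)\varphi(E^2),\qquad\sigma=-\tfrac12b\,\varphi(E^2).
\end{equation}
Its entropy $S_p$ per mode satisfies
\begin{equation}\label{eq:permode}
(\varepsilon+b)\gamma+b\sigma-TS_p=T\ln(1-e^{-\beta\varepsilon})+\Phi_\omega(\varepsilon).
\end{equation}
From \eqref{eq:mats} we get
\begin{equation}\label{eq:gdiff}
\gamma-\gamma_s=Tb\sum_{n\in\mathbb Z}\frac1{\nu_n^2+E^2}\,\frac{\nu_n^2-\varepsilon^2}{\nu_n^2+\varepsilon^2}.
\end{equation}
Together with $1\le\coth t\le1+1/t$, these formulas give
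\begin{equation}\label{eq:gbounds}
|\gamma-\gamma_s|\le|\sigma|\le\frac{\omega\tau}{2\varepsilon E},\qquad\int_p|\sigma|\lesssim\tau\omega^{1/2},\qquad|\gamma+\sigma|\le\frac\tau E .
\end{equation}
Either $\gamma_s=\gth$ or $s=\kappa^2$. Since $|\partial_s\gamma_s|\le T\varepsilon^{-2}$, in both cases
\begin{equation}\label{eq:massloss}
0\le\int_p(\gth-\gamma_s)\le T\int_p\Big(\frac1{p^2}-\frac1{p^2+\kappa^2}\Big)=\frac{T\kappa}{4\pi}.
\end{equation}

We claim that $\rho_0'=1-\int_p\gamma$ is nonnegative for small $\alpha$. It is at least $\rho_0-\int_p(\gamma-\gamma_s)$. For $T\le\Tc/2$ the claim follows from \eqref{eq:gbounds}. For $T>\Tc/2$ we drop the nonpositive term $n=0$ in \eqref{eq:gdiff} and find $\int_p(\gamma-\gamma_s)\lesssim T\omega^2\sum_{n\ge1}\nu_n^{-3/2}\lesssim\alpha\rho_0$. We now shift the zero mode by a Weyl transformation, so that $\langle a_x\rangle=(\rho_0')^{1/2}$.

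To obtain Dirichlet boundary conditions we use a standard isometry, as for instance in \cite{YY}. Let $d=L^{-1/2}$ and let the torus have side $L-d$. Let $\chi_1(t)$ equal $\sin(\pi t/2d)$ on $[0,d]$, one on $[d,L-d]$, and $\sin(\pi(L-t)/2d)$ on $[L-d,L]$. Put $\chi(x)=\prod_{i=1}^3\chi_1(x_i)$ on $\Lambda$. The periodization of $\chi^2$ equals one. Multiplication of periodic functions by $\chi$ is therefore an isometry into $L^2(\Lambda)$, and
\[
\|\nabla(\chi\psi)\|^2=\|\nabla\psi\|^2+\int_\Lambda|\nabla\chi|^2|\psi|^2 .
\]
Our trial state is the image of the shifted Gibbs state under the second quantization of this map. The entropy is unchanged, and the kinetic energy grows by $O(L^2/d)=o(L^3)$.

The functions $\gamma$, $\sigma$ and all their derivatives are integrable. Hence $\check\gamma$ and $\check\sigma$ decay faster than any power, and the truncated two-point functions on the torus are their periodizations. The trial state thus has density $(1+O(L^{-4}))\chi^2$. By the Hardy-Littlewood-Sobolev inequality, the Coulomb energy of its difference from the background is $O((L^2d)^{5/3})=o(L^3)$. By Wick's rule, the remaining part of the pair density is
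\[
\chi(x)^2\chi(y)^2\big[2\rho_0'(\check\gamma+\check\sigma)+\check\gamma^2+\check\sigma^2\big](x-y),
\]
with $\check\gamma$ and $\check\sigma$ periodized. The periodic images contribute $o(L^3)$ to the energy, because they are concentrated where $|x-y|\gtrsim L$. The Gibbs variational principle on Fock space and \eqref{eq:permode} now give
\begin{align}
f\le{}&\int_p\big[T\ln(1-e^{-\beta\varepsilon})-s\gamma\big]+\int_p\Phi_\omega(\varepsilon)\nonumber\\
&+\int_p\Big(\frac{4\pi\alpha\rho_0'}{p^2}-b\Big)(\gamma+\sigma)+\|\gamma\|_{\mathrm X}^2+\|\sigma\|_{\mathrm X}^2,\label{eq:trial}
\end{align}
where, for real $h$,
\[
\|h\|_{\mathrm X}^2=\frac\alpha2\int\frac{|\check h(x)|^2}{|x|}\dd x=2\pi\alpha\int_p\int_{p'}\frac{h(p)h(p')}{|p-p'|^2}.
\]
The last expression shows that $|h_1|\le h_2$ implies $\|h_1\|_{\mathrm X}\le\|h_2\|_{\mathrm X}$.

\subsection{The final estimate for the upper bound}

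The function $s\mapsto T\int_p\ln(1-e^{-\beta\varepsilon})$ is concave. Its tangent at $s=-\mu$ is $f_0+s\int_p\gth$. By \eqref{eq:gbounds} and \eqref{eq:massloss}, the first integral in \eqref{eq:trial} is therefore at most
\[
f_0+s\int_p(\gth-\gamma)\le f_0+C\tau\kappa^2(\kappa+\omega^{1/2}).
\]
The sum in the formula \eqref{eq:mats} for $\Phi_\omega$ decreases with $\varepsilon$, so the second integral is at most $\EB+C\omega^2\kappa$.

In the third integral we write the bracket as $4\pi\alpha(\rho_0'-\rho_0)p^{-2}+\frac12\omega^2(p^{-2}-\varepsilon^{-1})$. We have $|\rho_0'-\rho_0|\lesssim\tau(\kappa+\omega^{1/2})$ and $\int_p(p^2E)^{-1}\lesssim(\kappa+\omega^{1/2})^{-1}$. With \eqref{eq:gbounds} and $E\ge\omega$, this integral is at most $C\alpha\tau^2+C\tau\omega\kappa$. Note that $\alpha\tau^2=\tau\kappa^3$.

It remains to bound the exchange terms. By \eqref{eq:gbounds}, $|\sigma|\lesssim\tau(\varepsilon^{-1}-(\varepsilon+\omega)^{-1})$. The inverse Fourier transform of the right side lies between $0$ and $\tau e^{-\kappa|x|}\min\{1,\omega^{1/2}|x|\}/|x|$. Hence
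\[
\|\gamma-\gamma_s\|_{\mathrm X}^2\le\|\sigma\|_{\mathrm X}^2\lesssim\alpha\tau^2\omega^{1/2}/\kappa=\tau\kappa^2\omega^{1/2}.
\]
By Lemma~\ref{lem:app}(a), $0\le\check\gamma_s\le\cgth$ and $\check\gamma_s(x)\lesssim Te^{-\kappa|x|}/|x|+\min\{T^{3/2},|x|^{-3}\}$. We use the first bound for $|x|\le(\alpha T)^{-1/3}$ and the second elsewhere. Since $\kappa\ge(\alpha T)^{1/3}$, this gives $\|\gamma_s\|_{\mathrm X}^2\le\EX+C\alpha T^2$.

By \eqref{eq:cases}, $\tau\kappa^3=\alpha\tau^2=o(\cE)$. Also $\tau\omega^{3/2}\le\cE$. Collecting the estimates, with the triangle inequality for $\|\gamma\|_{\mathrm X}$, we obtain
\begin{equation}\label{eq:upper}
f\le f_0+\EB+\EX+C\cE\,(\alpha\tau^2/\cE)^{1/3}.
\end{equation}
This is the upper bound in \eqref{eq:main}. If $T/\Tc$ stays in a compact subset of $(0,1)$, then $\alpha\tau^2/\cE\sim\alpha^{1/4}$, and Lemma~\ref{lem:app}(b),(c) give the upper bound in \eqref{eq:below}.

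\section{Proof of the lower bound}\label{sec:lower}

\subsection{Reduction to the structure factor}

Let $N=L^3$. We regard $\Lambda$ as a subset of the torus $\mathbb T$ of side $L+\sqrt L$ and volume $V$. Momentum sums run over the dual lattice. For $Q\ge1$ and $0<m\le\frac12$ let
\begin{equation}
v(x)=\alpha\,\frac{e^{-m|x|}-e^{-Q|x|}}{|x|},\qquad\hat v(q)=\frac{4\pi\alpha(Q^2-m^2)}{(q^2+m^2)(q^2+Q^2)}\le\frac{4\pi\alpha}{q^2(1+q^2/Q^2)} .
\end{equation}
Let $u$ be an even function of bounded support with $0\le u\le\hat v$. It may depend on $L$. For $N$ bosons on $\mathbb T$ and $0\le\lambda\le1$ define
\begin{equation}
\hat\rho_q=\sum_{i=1}^Ne^{iq\cdot x_i},\qquad U=\frac1{2V}\sum_{q\ne0}u(q)|\hat\rho_q|^2,\qquad H_\lambda=-\sum_{i=1}^N\Delta_i+\lambda U .
\end{equation}
Denote by $F(\lambda)$ the free energy of $H_\lambda$, by $\Gamma_\lambda$ its canonical Gibbs state, and by $\langle\cdot\rangle$ the expectation in that state. The state is invariant under translations and under $x\mapsto-x$. We write
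\[
n_p=\langle a_p^*a_p\rangle,\qquad S_\lambda(k)=V^{-1}\langle|\hat\rho_k|^2\rangle,\qquad\|A\|_\Gamma=\langle A^*A\rangle^{1/2}.
\]
Let $\Gamma^\id$ be the grand canonical state of the ideal gas on $\mathbb T$ with $N$ particles on average. Its one-particle density matrix is $\gamma^\id$, with eigenvalues $n_p^\id$, and its free energy is $F^\id$. The relative entropy is $\cS(\Gamma,\Gamma^\id)=\tr\Gamma(\ln\Gamma-\ln\Gamma^\id)$.

We always take the limits in the order $L\to\infty$, $m\to0$, $\alpha\to0$. Estimates are meant for $L$ sufficiently large, depending on $\alpha,T,m$ but not on $\lambda$. Constants do not depend on any of these parameters.

\begin{lemma}\label{lem:reduction}
With $c_Q=Q/2+4\pi/Q^2$ we have
\begin{equation}\label{eq:reduction}
f\ge f_0-\alpha c_Q+\limsup_{L\to\infty}\int_0^1\frac1{2V}\sum_{k\ne0}u(k)S_\lambda(k)\dd\lambda .
\end{equation}
If $D>f-f_0+\alpha c_Q$, then for all $0\le\lambda\le1$,
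\begin{equation}\label{eq:apriori}
T\cS(\Gamma_\lambda,\Gamma^\id)+\lambda\langle U\rangle\le DV .
\end{equation}
\end{lemma}

\begin{proof}
We split the potential in \eqref{eq:W} as
\[
\frac1{|x|}=\frac{1-e^{-m|x|}}{|x|}+\frac{v(x)}\alpha+\frac{e^{-Q|x|}}{|x|}.
\]
The first part is positive definite and contributes at least $-Nm/2$. The last is positive and contributes at least $-4\pi N/Q^2$. With $\varsigma=\sum_i\delta_{x_i}-1_\Lambda\,\mathrm{d}x$ and $v(0)=\alpha(Q-m)$ we get
\begin{equation}\label{eq:Wlower}
\alpha W\ge\frac12\iint v(x-y)\dd\varsigma(x)\dd\varsigma(y)-\alpha c_QN\ge-\alpha c_QN .
\end{equation}
Replacing $v$ by its periodization changes the double integral by $O(N^2e^{-m\sqrt L})$. Write $\varsigma=\varsigma'+1_{\mathbb T\setminus\Lambda}\,\mathrm{d}x$ and expand. The term quadratic in $\varsigma'$ is at least $U$. Since $v\ge0$ and $\varsigma'\ge-\mathrm{d}x$, the other terms are at least $-\hat v(0)|\mathbb T\setminus\Lambda|=-o(V)$. Extending wave functions by zero and using the min-max principle, we conclude that $f\ge\limsup F(1)/V-\alpha c_Q$.

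The left side of \eqref{eq:apriori} equals $F(\lambda)-F^\id$. In particular, $F(0)\ge F^\id$. Both claims now follow from $F'(\lambda)=\langle U\rangle\ge0$ and $F^\id/V\to f_0$.
\end{proof}

\subsection{Commutator inequalities}

For $k\neq0$ and a real function $g$ of at most linear growth let
\begin{equation}\label{eq:G}
G=\sum_pg(p)\,a_{p+k}^*a_p .
\end{equation}
Since $U$ is a trigonometric polynomial, $\Gamma_\lambda$ has a smooth kernel, and all sums and traces below converge. A computation with one-body operators gives
\begin{align}
X_q&:=[\hat\rho_q,G]=\sum_p\xi_q(p)\,a_{p+k+q}^*a_p,&\xi_q(p)&=g(p)-g(p+q),\label{eq:X}\\
Y_q&:=[G^*,X_q]=\sum_p\eta_q(p)\,a_{p+q}^*a_p,&\eta_q(p)&=g(p+q)\xi_q(p)-g(p-k)\xi_q(p-k).\label{eq:Y}
\end{align}
We shall need the three quantities
\begin{align}
A&:=\frac1V\langle X_{-k}\rangle=\frac1V\sum_pg(p)(n_p-n_{p+k}),\label{eq:A}\\
B&:=\frac1V\langle[G^*,[H_0,G]]\rangle=\frac1V\sum_pg(p)^2\big((p+k)^2-p^2\big)(n_p-n_{p+k}),\label{eq:B}\\
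I&:=\frac1V\langle[G^*,[U,G]]\rangle=\frac1{2V^2}\sum_{q\ne0}u(q)\big\langle\{X_q^*,X_q\}+\{\hat\rho_{-q},Y_q\}\big\rangle .\label{eq:I}
\end{align}
The next lemma is standard. Its first part is Bogoliubov's inequality.

\begin{lemma}
For every $g$,
\begin{equation}\label{eq:bog}
S_\lambda(k)\,(B+\lambda I)\ge TA^2 .
\end{equation}
For $g(p)=(p+k)^2-p^2$ we have $A=2k^2N/V$ and
\begin{equation}\label{eq:jensen}
S_\lambda(k)\ge\frac A2\,\varphi\Big(\frac{B+\lambda I}A\Big).
\end{equation}
\end{lemma}

\begin{proof}
Work in an eigenbasis of $H_\lambda$, with energies $E_i$ and Gibbs weights $w_i$. Let $r_{ji}$ and $G_{ji}$ be the matrix elements of $\hat\rho_k$ and $G$. Then
\begin{gather*}
2VS_\lambda(k)=\sum_{i,j}|r_{ji}|^2(w_i+w_j),\qquad VA=\sum_{i,j}\overline{r_{ji}}\,G_{ji}(w_i-w_j),\\
V(B+\lambda I)=\sum_{i,j}|G_{ji}|^2(w_i-w_j)(E_j-E_i).
\end{gather*}
If $E_i\ne E_j$, then $w_i+w_j=(w_i-w_j)(E_j-E_i)\varphi((E_j-E_i)^2)$. Eq.~\eqref{eq:bog} follows from $\varphi(z)\ge2T/z$ and the Cauchy-Schwarz inequality. For the special choice of $g$ we have $G=[H_\lambda,\hat\rho_k]$, that is, $G_{ji}=(E_j-E_i)r_{ji}$. The function $\varphi$ is convex by \eqref{eq:mats}, and \eqref{eq:jensen} is Jensen's inequality for the weights $|r_{ji}|^2(w_i-w_j)(E_j-E_i)/(VA)$.
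\end{proof}

\subsection{Low temperatures}\label{sec:low}

Suppose that $T\le\alpha^{3/14}$. We choose $Q=\alpha^{-1/4}$ and $u(q)=\hat v(q)\chi(q/L^4)$, where $0\le\chi\le1$ is smooth, radial, compactly supported and equal to one on the unit ball. By \eqref{eq:upper} we can take $D=C\alpha^{3/4}$ in \eqref{eq:apriori}. We claim that
\begin{equation}\label{eq:lowapriori}
\frac1V\langle H_0\rangle+\frac\lambda V\sum_{q\ne0}\hat v(q)S_\lambda(q)\lesssim T^{5/2}+D=:D_1 .
\end{equation}
For the second term this follows from \eqref{eq:apriori}, since $S_\lambda\le N^2/V$ shows that the momenta $|q|\ge L^4$ contribute $O(L^{-1})$. For the first, let $S$ be the entropy of $\Gamma_\lambda$. Then $\langle H_0\rangle-TS\le F^\id+DV\le DV$. The variational principle for the ideal gas at temperature $2T$ gives $\frac12\langle H_0\rangle-TS\ge-CT^{5/2}V$, and we subtract the two inequalities.

We apply \eqref{eq:jensen} for $|k|\ge m$. Here
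\[
B=\frac1V\sum_p\big(2|k|^6+24k^2(k\cdot p)^2\big)n_p,\qquad\xi_q=-2k\cdot q,\qquad\eta_q=-4(k\cdot q)(k\cdot q+k^2).
\]
With $J(q)=(k\cdot q)^2u(q)$ and $S_\lambda(0)=N^2/V$, the symmetry $q\mapsto-q$ turns \eqref{eq:I} into
\[
I=\frac2V\sum_qS_\lambda(q)\big[J(q+k)+J(q-k)-2J(q)\big].
\]
The term $q=0$ is at most $\omega_1^2A$, where $\omega_1^2=8\pi\alpha$. For $q\ne0$ the bracket is at most $C|k|^4(1+k^2/Q^2)\hat v(q)$. Indeed, for $|q|\le2|k|$ this follows from $0\le J\le4\pi\alpha k^2$ and $\hat v(q)\gtrsim\alpha k^{-2}(1+k^2/Q^2)^{-1}$. For $|q|>2|k|$ it follows from Taylor's formula, because $|\nabla^2J|\lesssim k^2\hat v(q)$ on the segment from $q-k$ to $q+k$. With \eqref{eq:lowapriori} we obtain
\[
\frac{B+\lambda I}A\le z+CD_1k^2(1+k^2/Q^2),\qquad z=|k|^4+\lambda\omega_1^2 .
\]
The function $\varphi$ is decreasing and convex, and $|\varphi'(z)|\le\varphi(z)/z\le z^{-3/2}+2Tz^{-2}$. Hence
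\begin{equation}
\frac VNS_\lambda(k)\ge k^2\varphi(z)-CD_1|k|^4(1+k^2/Q^2)\big(z^{-3/2}+Tz^{-2}\big).
\end{equation}

We insert this into \eqref{eq:reduction} for $m\le|k|\le1/m$, and use $S_\lambda\ge0$ otherwise. Then we let $L\to\infty$ and $m\to0$, using dominated convergence. The error term contributes at most
\[
C\alpha D_1\int_0^1\int_kk^2\big(z^{-3/2}+Tz^{-2}\big)\dd\lambda\lesssim D_1(T+\omega_1)\omega_1^{1/2}\lesssim\alpha^{1/28}\cE .
\]
In the main term we use $\alpha Q/2=\int_k\omega_1^2/(4k^2(1+k^2/Q^2))$ and integrate over $\lambda$ with the help of \eqref{eq:mats}. The result is
\begin{equation}
f\ge f_0+\int_k\frac{\Phi_{\omega_1}(k^2)}{1+k^2/Q^2}-\frac{4\pi\alpha}{Q^2}-C\alpha^{1/28}\cE .
\end{equation}
Here $\alpha Q^{-2}=\alpha^{3/2}=o(\cE)$. Since $\Phi_{\omega_1}(k^2)\le T\omega_1^2/|k|^4$ by Lemma~\ref{lem:app}(c), removing the denominator costs at most $CT\omega_1^2/Q=o(\cE)$. Finally, the first term in \eqref{eq:Phi} increases with $\omega$, and the integral of the second is a constant times $\omega^{5/2}$. Since $\omega_1\ge\omega$ and $\omega_1/\omega\to1$, we arrive at $f\ge f_0+\EB-o(\cE)$. In view of \eqref{eq:cases}, this is the lower bound in \eqref{eq:main}.

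\subsection{The thermal cloud}

In the rest of Section~\ref{sec:lower} we assume $T\ge\alpha^{3/14}$. Then $\omega/T\to0$, and \eqref{eq:cases} implies $\alpha=o(\cE)$. We choose
\begin{equation}\label{eq:choices}
Q=1,\qquad u(q)=\hat v(q)1_{|q|\le11},\qquad D=C\cE,\qquad\Theta=\Big(\frac D{\lambda\alpha}\Big)^{1/2}\ge1,
\end{equation}
where $0<\lambda\le1$. By \eqref{eq:upper}, the bound \eqref{eq:apriori} holds if $C$ is large enough.

We use the coercivity estimate of \cite{DSY} in the scalar form established in the proof of Lemma~4.1 there. For $x\ge0$ and $y>0$,
\begin{equation}\label{eq:DSY}
\mathfrak s(x,y):=x\ln\frac xy-(1+x)\ln\frac{1+x}{1+y}\gtrsim\frac{(x-y)^2}{(x+y)(1+y)} .
\end{equation}

\begin{lemma}\label{lem:coer}
Let $\Gamma$ be any $N$-particle state on $\mathbb T$, with occupation numbers $n_p$ and $\cS(\Gamma,\Gamma^\id)\le\beta DV$. If $r>0$ and $|h(p)-h(0)|\le\min\{1,r^2p^2\}$, then
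\begin{equation}
\Big|\frac1V\sum_ph(p)(n_p-n_p^\id)\Big|\lesssim D(\beta+r^2)+(TDr)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Both states have $N$ particles on average, so we may assume $h(0)=0$. Let $\mathfrak s_p=\mathfrak s(n_p,n_p^\id)$. By subadditivity, the entropy of $\Gamma$ is at most $\sum_p[(1+n_p)\ln(1+n_p)-n_p\ln n_p]$. This gives $\sum_p\mathfrak s_p\le\cS(\Gamma,\Gamma^\id)\le\beta DV$. From \eqref{eq:DSY} and $x+y\le|x-y|+2y$ we get
\[
|n_p-n_p^\id|\lesssim\mathfrak s_p(1+n_p^\id)+\big(\mathfrak s_p\,n_p^\id(1+n_p^\id)\big)^{1/2}.
\]
For $p\ne0$ we have $n_p^\id\le T/p^2$ and $n_p^\id(1+n_p^\id)\le T^2/|p|^4$. The claim follows from the Cauchy-Schwarz inequality and $V^{-1}\sum_{p\ne0}\min\{|p|^{-4},r^4\}\lesssim r$.
\end{proof}

Lemma~\ref{lem:coer} only controls averages over the whole torus. It leaves open that the cloud is depleted in some regions, and the condensate correspondingly denser. The next lemma rules this out.

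Fix $c>0$, on which constants may depend, and consider cubes of side $\ell$ with $c\le\ell\le1/m$. For such a cube, let $\Pi$ be the projection onto the functions that are supported in it and have mean zero. Let $\cN^+$ be the second quantization of $\Pi$, and let $\bar N=\tr\Pi\gamma^\id$.

\begin{lemma}\label{lem:cloud}
We have $\ell^{-3}\|(\bar N-\cN^+)_+\|_\Gamma\lesssim\ell^{-1}+D(\ell^2+\beta)$.
\end{lemma}

\begin{proof}
Choose $n\sim V/\ell^3$ disjoint translates of the cube, with projections $\Pi_j$. The operators $R_j=\bar N-\cN_j^+$ commute. For $t_j\ge0$ put $\Xi=\sum_j(1-e^{-t_j})\Pi_j$ and $\Omega=\Xi^{1/2}\gamma^\id\Xi^{1/2}$. Since $\Gamma^\id$ is quasi-free,
\begin{equation}\label{eq:det}
\tr\Gamma^\id e^{-\sum_jt_j\cN_j^+}=\det(1+\Omega)^{-1}\le\exp\big(-\tr\Omega+\tfrac12\tr\Omega^2\big).
\end{equation}
Here $\tr\Omega\ge\bar N\sum_j(t_j-t_j^2/2)$ and $\bar N\lesssim T^{3/2}\ell^3$.

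To bound $\tr\Omega^2$, let $\psi=\sum_j\psi_j$ with $\psi_j=\Pi_j\psi_j$. This function is orthogonal to the constants, so
\[
\langle\psi,\gamma^\id\psi\rangle\le T\sup_{\phi\in H^1(\mathbb T)}\big(2\operatorname{Re}\langle\psi,\phi\rangle-\|\nabla\phi\|^2\big)\le T\sum_j\langle\psi_j,(-\Delta_j^{\mathrm N})^{-1}\psi_j\rangle,
\]
where $\Delta^{\mathrm N}_j$ is the Neumann Laplacian in the $j$-th cube. Thus $0\le\Omega\le T\bigoplus_jt_j(-\Delta_j^{\mathrm N})^{-1}\Pi_j$, and $\tr\Omega^2\lesssim T^2\ell^4\sum_jt_j^2$. With $r=\ell+\beta^{1/2}$ and $\Sigma=CT^2\ell^3r$, Eq.~\eqref{eq:det} yields
\begin{equation}\label{eq:subg}
\tr\Gamma^\id e^{\sum_jt_jR_j}\le e^{\Sigma\sum_jt_j^2/2}\qquad\text{for all }t_j\ge0 .
\end{equation}

If $\zeta$ is a standard Gaussian variable, then $e^{x_+^2/(4\Sigma)}\le2\,\mathbb E\,e^{\zeta_+x/\sqrt{2\Sigma}}$ for every real $x$. We use this for each $R_j$, with independent Gaussians, and apply \eqref{eq:subg}. For the bounded operator $O=\sum_j(R_j)_+^2/(4\Sigma)$ this gives
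\[
\tr\Gamma^\id e^{O}\le\big(2\,\mathbb E\,e^{\zeta^2/4}\big)^n=(2\sqrt2)^n .
\]
The Gibbs variational principle and the Golden-Thompson inequality imply $\langle O\rangle\le\cS(\Gamma_\lambda,\Gamma^\id)+\ln\tr\Gamma^\id e^O$. By translation invariance and \eqref{eq:apriori},
\[
\ell^{-6}\langle(R_1)_+^2\rangle\lesssim T^2r\,(\beta D+\ell^{-3})\lesssim TDr+\ell^{-2}.
\]
The claim follows from $(TDr)^{1/2}\le T/r+Dr^2$ and $T\lesssim1$.
\end{proof}

\subsection{The condensate}

Let $\phi_\ell(y)$ be the average of $a_x$ over the cube of side $\ell$ centered at $y$, that is,
\[
\phi_\ell(y)=V^{-1/2}\sum_pj(\ell p)e^{ip\cdot y}a_p,\qquad j(p)=\prod_{i=1}^3\frac{\sin(p_i/2)}{p_i/2}.
\]
Splitting the sum at $|p|=1/\ell$ and using $V^{-1}\sum_pj(\ell p)^2=\ell^{-3}$, we see that
\begin{equation}\label{eq:lowmodes}
\frac1V\sum_{p\ne0}j(\ell p)^2n_p^\id\le\frac TV\sum_{p\ne0}\frac{j(\ell p)^2}{p^2}\lesssim\frac T\ell .
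\end{equation}

\begin{lemma}\label{lem:order}
Let $c\le\ell,\ell'\le1/m$ and $y,z\in\R^3$. Put
\[
r=\ell+\ell'+\beta^{1/2}+|y-z|,\qquad\delta=\Theta/\ell+Dr^2,\qquad\delta'=\Theta/\ell'+Dr^2 .
\]
Then $O=\phi_{\ell'}^*(y)\phi_\ell(z)$ satisfies
\begin{equation}\label{eq:order}
|\langle O\rangle-\rho_0|\lesssim\delta+\delta',\qquad\|O-\rho_0\|_\Gamma^2\lesssim\rho_0(\delta+\delta')+\delta\delta' .
\end{equation}
\end{lemma}

\begin{proof}
We have $\langle O\rangle=V^{-1}\sum_ph(p)n_p$ with $h(p)=j(\ell p)j(\ell'p)\cos(p\cdot(y-z))$, and $|h(p)-1|\lesssim\min\{1,r^2p^2\}$. The first bound follows from Lemma~\ref{lem:coer}, Eq.~\eqref{eq:lowmodes} and $n_0^\id/V\to\rho_0$.

For the second bound, consider the cube of side $\ell$ centered at $z$. The number of particles in it is $\cN=\cN^0+\cN^+$, where $\cN^0=\ell^3\phi_\ell^*(z)\phi_\ell(z)$. These three operators commute. We first bound $\cN$ by the interaction energy.

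By a theorem of Selberg (see \cite{Vaaler}), the characteristic function of an interval of length $\ell$ has a majorant with integral $\ell+1$ whose Fourier transform vanishes outside $[-2\pi,2\pi]$. The product $w$ of three such functions majorizes the characteristic function of the cube, and differs from it by $O(\ell^2)$ in $L^1$. Hence $\hat w(q)=0$ for $|q|>11$, and otherwise
\[
|\hat w(q)|^2\lesssim\ell^4\min\{\ell^2,q^{-2}\}+\ell^4\lesssim\ell^4u(q)/\alpha .
\]
Periodizing $w$ gives the inequality of multiplication operators
\[
\cN\le\frac NV(\ell+1)^3+\frac1V\sum_{q\ne0}\hat w(q)\hat\rho_q .
\]
By translation invariance and \eqref{eq:apriori}, the second moment of the last term is $V^{-1}\sum_{q\ne0}|\hat w(q)|^2S_\lambda(q)\lesssim\ell^4\Theta^2$. Therefore $\|(\cN-\ell^3)_+\|_\Gamma\lesssim\ell^2\Theta$.

Next, $\ell^{-3}\bar N=V^{-1}\sum_p(1-j(\ell p)^2)n_p^\id\ge1-\rho_0-C/\ell$ by \eqref{eq:lowmodes}. In the joint spectral representation,
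\[
0\le\cN^0\le(\ell^3-\bar N)+(\cN-\ell^3)_++(\bar N-\cN^+)_+ .
\]
With Lemma~\ref{lem:cloud} we conclude that
\begin{equation}\label{eq:N0}
\|\cN^0\|_\Gamma+2\le\ell^3(\rho_0+C\delta).
\end{equation}
The same holds, with $\ell'$ and $\delta'$, for $\tilde\cN^0=\ell'^3\phi^*_{\ell'}(y)\phi_{\ell'}(y)$.

Let $a=\ell^{3/2}\phi_\ell(z)$ and $\tilde a=\ell'^{3/2}\phi_{\ell'}(y)$. These operators annihilate normalized functions, so $[a,\tilde a^*]$ is a number of modulus at most one. Moreover,
\[
a^*\tilde a\tilde a^*a=\cN^0\tilde\cN^0-[a,\tilde a^*]\,a^*\tilde a+\cN^0 .
\]
By the Cauchy-Schwarz inequality, the expectation of this operator is at most $(\|\cN^0\|_\Gamma+2)(\|\tilde\cN^0\|_\Gamma+2)$. Hence \eqref{eq:N0} gives $\|O\|_\Gamma^2\le(\rho_0+C\delta)(\rho_0+C\delta')$. We insert this and the first bound into $\|O-\rho_0\|_\Gamma^2=\|O\|_\Gamma^2-2\rho_0\langle O\rangle+\rho_0^2$.
\end{proof}

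We now extend Lemma~\ref{lem:order} to smooth symbols. Let $m\le K\le T^{1/2}$ and $K\le P\le44$, and put
\begin{equation}\label{eq:delta}
\delta_P=\Theta P+DK^{-2}.
\end{equation}
If $M(p',p)=\int e^{-ip'\cdot y+ip\cdot z}\dd\mathfrak m(y,z)$ for a complex measure $\mathfrak m$ on $\R^6$, we set
\[
[M]=\int(1+K|y|+K|z|)^2\dd|\mathfrak m|(y,z).
\]
This norm is submultiplicative. If $\psi\in C_c^\infty(\R^3)$, $|t|,|t'|\le1$ and $p_0\in\R^3$, then
\begin{equation}\label{eq:factor}
\big[\psi\big((t'p'+tp+p_0)/P\big)\big]\le C_\psi .
\end{equation}
Fix $C_0\ge1$. We call $M$ \emph{admissible at scale $P$} if $M=M_1+M_2$ with $[M_i]\le C_0/P$, where $M_1$ is supported in $\{|p'|\le C_0P,\ |p|\le C_0K\}$ and $M_2$ in $\{|p'|\le C_0K,\ |p|\le C_0P\}$.

\begin{lemma}\label{lem:symbol}
Let $M$ be admissible at scale $P$ and $Z=V^{-1}\sum_{p',p}M(p',p)a_{p'}^*a_p$. Then
\begin{equation}
\max\{\|Z\|_\Gamma^2,\|Z^*\|_\Gamma^2\}\le\rho_0^2|M(0,0)|^2+CP^{-2}\delta_P(\rho_0+\delta_K).
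\end{equation}
\end{lemma}

\begin{proof}
Let $z_0=\rho_0M(0,0)$, so that $|z_0|\lesssim\rho_0/P$. We claim that
\begin{equation}\label{eq:Zclaim}
|\langle Z\rangle-z_0|\lesssim P^{-1}\delta_P,\qquad\|Z-z_0\|_\Gamma\lesssim P^{-1}\big(\delta_P(\rho_0+\delta_K)\big)^{1/2}.
\end{equation}
By the triangle inequality and symmetry it suffices to treat $M=M_1$. Let $\ell=1/(C_0K)$ and $\ell'=1/(C_0P)$. Choose $\psi\in C_c^\infty$ with $\psi j=1$ on the unit ball, and let $\mathfrak m$ be the measure belonging to $M(p',p)\psi(\ell'p')\psi(\ell p)$. This symbol has norm $\lesssim1/P$, and
\[
Z-z_0=\int\big(\phi_{\ell'}^*(y)\phi_\ell(z)-\rho_0\big)\dd\mathfrak m(y,z).
\]
In Lemma~\ref{lem:order} we have $r\lesssim(1+K|y|+K|z|)/K$. Thus $\delta/\delta_K$ and $\delta'/\delta_P$ are both $\lesssim(1+K|y|+K|z|)^2$. Since $\delta_K\le\delta_P$, integrating \eqref{eq:order} gives \eqref{eq:Zclaim}.

The bound on $\|Z\|_\Gamma^2=|z_0|^2+2\operatorname{Re}\overline{z_0}(\langle Z\rangle-z_0)+\|Z-z_0\|_\Gamma^2$ follows. The operator $Z^*$ has the symbol $\overline{M(p,p')}$, which is admissible as well.
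\end{proof}

\subsection{The double commutator}

Fix a unit vector $e$ and a real function $\mathsf g\in C_c^\infty(\R^3)$. Constants may now depend on $\mathsf g$. For $m\le K=|k|\le T^{1/2}$ we use in \eqref{eq:G} the function $g(p)=\mathsf g(\mathcal Rp/K)$, where $\mathcal R$ is a rotation with $\mathcal Rk=Ke$. The operator $G$ then acts only on momenta $\lesssim K$.

\begin{proposition}\label{prop:ABI}
Let $\delta_*=DK^{-2}+(TD/K)^{1/2}$ and $\gamma_k(p)=\gth(p)-\gth(p+k)$. Then
\begin{align}
A&=\rho_0\big(g(0)-g(-k)\big)+\int_pg\,\gamma_k+O(\delta_*),\label{eq:Aest}\\
B&=\rho_0K^2\big(g(0)^2+g(-k)^2\big)+\int_pg^2\big((p+k)^2-p^2\big)\gamma_k+O(K^2\delta_*),\label{eq:Best}\\
I&\le\frac{4\pi\alpha}{K^2}\Big(\rho_0^2\big(g(0)-g(-k)\big)^2+C\delta_K(\rho_0+\delta_K)\Big).\label{eq:Iest}
\end{align}
\end{proposition}

\begin{proof}
By \eqref{eq:A} and \eqref{eq:B}, both $A$ and $B/K^2$ have the form $V^{-1}\sum_ph(\mathcal Rp/K)n_p$ with a fixed $h\in C_c^\infty$. Since $n_p=n_{-p}$, we may replace $h$ by its even part. Lemma~\ref{lem:coer} with $r=1/K$ and Eq.~\eqref{eq:idlimit} then give \eqref{eq:Aest} and \eqref{eq:Best}.

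To prove \eqref{eq:Iest} we show that
\begin{align}
\frac1{V^2}\sum_{0<|q|\le11}\frac{\|X_q\|_\Gamma^2}{q^2}&\le\frac1{K^2}\Big(\rho_0^2\big(g(0)-g(-k)\big)^2+C\delta_K(\rho_0+\delta_K)\Big),\label{eq:Xsum}\\
\frac1{V^2}\sum_{0<|q|\le11}\frac{\|Y_q\|_\Gamma^2}{q^2}&\l| \frac{C(\rho_0+\delta_K)^2}{K^2},\label{eq:Ysum}
\end{align}
and that the same bounds hold for $X_q^*$ and $Y_q^*$. Choose smooth radial functions $\psi_0$, supported in $|q|\le\frac12$, and $\psi$, supported in $\frac14\le|q|\le1$, such that
\[
\psi_0(q/K)^2+\sum_{P=K,2K,4K,\dots}\psi(q/P)^2=1 .
\]
Only scales $P\le44$ contribute to the sums.

For \eqref{eq:Xsum} put $q=p'-p-k$ and $M_P(p',p)=\psi(q/P)|q|^{-1}\xi_q(p)$. Since $\xi_q(p)=g(p)-g(p'-k)$, Eq.~\eqref{eq:factor} shows that $M_P$ is admissible at scale $P$, with $C_0$ depending only on $\mathsf g$. The corresponding operator is $Z=V^{-1}\sum_q\psi(q/P)|q|^{-1}X_q$. Different $X_q$ carry different momenta, so translation invariance gives
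\[
\|Z\|_\Gamma^2=\frac1{V^2}\sum_q\psi(q/P)^2\,\frac{\|X_q\|_\Gamma^2}{q^2}.
\]
The point $p'=p=0$ corresponds to $q=-k$. Hence $\sum_P|M_P(0,0)|^2\le K^{-2}(g(0)-g(-k))^2$.

For the piece with $\psi_0$ we write
\begin{equation}\label{eq:taylor}
\xi_q(p)=-\sum_{i=1}^3q_i\int_0^1\partial_ig(p+tq)\dd t .
\end{equation}
Accordingly $X_q=\sum_iq_iX_{q,i}$, and $q^{-2}\|X_q\|_\Gamma^2\le\sum_i\|X_{q,i}\|_\Gamma^2$. The three symbols $\psi_0(q/K)\int_0^1\partial_ig(p+tq)\dd t$ are admissible at scale $K$ and vanish at $p'=p=0$. We apply Lemma~\ref{lem:symbol} to all pieces. Since $\sum_PP^{-2}\delta_P\lesssim K^{-2}\delta_K$, this proves \eqref{eq:Xsum} and its version for $X_q^*$.

For \eqref{eq:Ysum} we argue in the same way, with $q=p'-p$ and $\eta_q$ in place of $\xi_q$. The two terms of $\eta_q$ in \eqref{eq:Y} contain the factors $g(p')$ and $g(p-k)$, which give the support conditions. In the piece with $\psi_0$ we insert \eqref{eq:taylor} into both terms. The values at $p'=p=0$ are bounded by $|M(0,0)|\le[M]\lesssim1/P$.

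Finally we return to \eqref{eq:I}. Since $u(q)\le4\pi\alpha/q^2$, the terms with $X_q$ are bounded as claimed. By \eqref{eq:apriori}, $V^{-2}\sum_{q\neq0}u(q)\|\hat\rho_q\|_\Gamma^2\le2\alpha\Theta^2$. The Cauchy-Schwarz inequality and \eqref{eq:Ysum} therefore bound the terms with $Y_q$ by
\[
C\alpha\Theta K^{-1}(\rho_0+\delta_K)\le C\alpha K^{-2}\delta_K(\rho_0+\delta_K).\qedhere
\]
\end{proof}

\subsection{The final estimate for the lower bound}

Passing to a subsequence, we may assume $T\omega^{3/2}/\cE\to\theta\in[0,1]$. Then $\EX/\cE\to1-\theta$. By Lemma~\ref{lem:app}(c), $\EB=T\omega^{3/2}/(6\sqrt2\pi)+o(\cE)$. In \eqref{eq:reduction} we have $\alpha c_Q=o(\cE)$, and all terms of the sum are nonnegative. It therefore suffices to recover $\EB$ when $\theta>0$ and $\EX$ when $\theta<1$, from disjoint sets of momenta.

\emph{The contribution of the condensate.} Let $\theta>0$. Choose $\mathsf g$ with $\mathsf g(0)=1$ and $\mathsf g(-e)=-1$. The integrals in \eqref{eq:Aest} and \eqref{eq:Best} are $O(TK)$ and $O(TK^3)$, and $TK+\delta_*\lesssim\delta_K$. Thus $A=2\rho_0+O(\delta_K)$ and $B=K^2(2\rho_0+O(\delta_K))$. Eqs.~\eqref{eq:bog} and \eqref{eq:Iest} give
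\begin{equation}\label{eq:Scond}
S_\lambda(k)\ge\frac{2T\rho_0K^2}{K^4+\lambda\omega^2}\Big(1-C\frac{\delta_K}{\rho_0}\Big).
\end{equation}
If $\delta_K/\rho_0$ is not small, this holds trivially for large $C$.

Put $K=\omega^{1/2}t$ and $\epsilon=D/(\omega\rho_0)$. By \eqref{eq:choices} and \eqref{eq:delta},
\[
\frac{\delta_K}{\rho_0}\lesssim t\sqrt{\frac\epsilon\lambda}+\frac\epsilon{t^2},\qquad\quad\epsilon\lesssim\frac{T\omega^{1/2}}{\theta\rho_0}=\frac{8\pi\alpha T^2}{\theta\,T\omega^{3/2}}\to0 .
\]
Let $1\le R\le(T/\omega)^{1/2}$. After the limits $L\to\infty$ and $m\to0$, the momenta $m\le K\le R\omega^{1/2}$ contribute to \eqref{eq:reduction} at least
\begin{align}
&\frac{T\omega^{3/2}}{4\pi^2}\int_0^1\!\int_0^R\frac{t^2}{t^4+\lambda}\;\frac{1-Ct\sqrt{\epsilon/\lambda}-C\epsilon t^{-2}}{1+\omega t^2}\dd t\dd\lambda\nonumber\\
&\qquad\ge\frac{T\omega^{3/2}}{6\sqrt2\,\pi}\Big(1-C\big(R^{-1}+\epsilon^{1/2}\ln(2R)+\epsilon\big)\Big).\label{eq:condcontr}
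\end{align}
Here we used $\int_0^\infty t^2\ln(1+t^{-4})\dd t=\sqrt2\pi/3$ and $\omega R\lesssim1/R$. Letting first $\alpha\to0$ and then $R\to\infty$, we recover $\EB$ up to $o(\cE)$.

If $T/\Tc$ stays in a compact subset of $(0,1)$, then $\theta=1$ and $\epsilon\sim\alpha^{1/4}$. With $R=(T/\omega)^{1/2}$ the relative error in \eqref{eq:condcontr} is $O(\alpha^{1/8}|\ln\alpha|)$, and that from $\alpha c_Q$ is $O(\alpha^{1/4})$. This proves the lower bound in \eqref{eq:below}.

\emph{The contribution of the cloud.} Let $\theta<1$. Then $T_*=\Tc$ by \eqref{eq:cases}. Put $K_*=\max\{|\mu|^{1/2},\alpha^{1/3}\}$ and $\mathcal L=\ln(1/K_*)\to\infty$. By Lemma~\ref{lem:app}(b), $\EX=\alpha T^2\mathcal L/(8\pi)+O(\alpha)$. Hence $\cE\lesssim\alpha\mathcal L$, with a constant depending on $\theta$, and
\begin{equation}\label{eq:window}
D\lesssim K_*^3\mathcal L,\qquad\omega^{1/2}\lesssim K_*\mathcal L^{1/3},\qquad\rho_0\lesssim K_*\mathcal L^{4/3}.
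\end{equation}
We use the momenta $K_*\mathcal L\le K\le1/\mathcal L$. For fixed $R$ and small $\alpha$ they are disjoint from those used above.

Let $d(p)=(p+e)^2-p^2$. We choose $\mathsf g=\chi/d$, where $0\le\chi\le1$ is smooth and nonzero, with compact support disjoint from $\{d=0\}\cup\{0,-e\}$. Define
\[
b_n=\int_p\frac{\chi(p)^n}{p^2(p+e)^2},\qquad n=1,2 .
\]
Then $0<b_2\le b_1$. Since $\int_pp^{-2}(p+e)^{-2}=1/8$, the number $b_1$ can be made as close to $1/8$ as we like.

The following estimates are uniform in $\lambda$ and in our range of $K$. On the support of $g$ we have $|p|\sim|p+k|\sim K$. Since $|\mu|\ll K^2\ll T$, we have $\gth(p)=Tp^{-2}(1+o(1))$ there, and likewise at $p+k$. By \eqref{eq:window}, $\delta_*=o(K)$. As $g(0)=g(-k)=0$, Proposition~\ref{prop:ABI} gives
\[
A=TK(b_1+o(1)),\qquad B=TK^3(b_2+o(1)),
\]
and, again by \eqref{eq:window},
\[
\frac{\lambda I}{K^3}\lesssim\frac{\lambda\alpha(\rho_0^2+\delta_K^2)}{K^5}\lesssim\frac{\alpha\rho_0^2}{K^5}+\frac D{K^3}+\frac{\alpha D^2}{K^9}\lesssim\mathcal L^{-2}.
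\]
Eq.~\eqref{eq:bog} now yields $S_\lambda(k)\ge(b_1-o(1))T^2/K$. These momenta thus contribute to \eqref{eq:reduction} at least
\[
(b_1-o(1))\frac{\alpha T^2}\pi\int_{K_*\mathcal L}^{1/\mathcal L}\frac{\mathrm{d}K}K=(8b_1-o(1))\,\EX .
\]
Letting $b_1\to1/8$ after $\alpha\to0$, we recover $\EX$ up to $o(\cE)$.

This proves the lower bound in \eqref{eq:main}. Eq.~\eqref{eq:crit} follows from \eqref{eq:main} and Lemma~\ref{lem:app}(b), since $\omega=\mu=0$ at $\Tc$.

\section{Proof of the estimate for the one-particle density matrix}\label{sec:pdm}

Let $T/\Tc$ stay in a compact subset of $(0,1)$. Let $\Gamma$ be the canonical Gibbs state of $H$ in $\Lambda$, regarded as a state on $\mathbb T$. By \eqref{eq:Wlower} with $Q=1$ and by \eqref{eq:below}, for large $L$,
\[
T\cS(\Gamma,\Gamma^\id)=-T\ln\tr e^{-\beta H}-\alpha\tr W\Gamma-F^\id\lesssim\alpha^{3/4}V .
\]
The kernel of $\Gamma$ is real, so $\gamma_L(y)=L^{-3}\sum_p\cos(p\cdot y)\,n_p$ for $|y|<\sqrt L$, where $n_p$ are the occupation numbers of $\Gamma$. Lemma~\ref{lem:coer} with $r=1+|y|$ and Eq.~\eqref{eq:idlimit} give
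\[
\limsup_{L\to\infty}\big|\gamma_L(y)-\rho_0-\cgth(y)\big|\lesssim\alpha^{3/4}r^2+\alpha^{3/8}r^{1/2}.
\]
This implies \eqref{eq:pdm} if $\alpha^{3/8}r\le1$. Otherwise \eqref{eq:pdm} holds because its left side is at most $2$. Theorem~\ref{thm:main} is proved. \qed

\appendix
\section{The ideal gas and the correction terms}\label{sec:app}

We first recall the thermodynamic limit of $\Gamma^\id$. For $p\ne0$ the numbers $n_p^\id$ are dominated by the integrable, radially decreasing function $(e^{\beta p^2}-1)^{-1}$, so the Riemann sums over $p\ne0$ converge. It follows that the chemical potential tends to $\mu$, that $n_0^\id/V\to\rho_0$, and that
\begin{equation}\label{eq:idlimit}
\frac{F^\id}V\to f_0,\qquad\frac1V\sum_ph(p)n_p^\id\to\rho_0h(0)+\int_ph\,\gth .
\end{equation}
The last limit is uniform on bounded equicontinuous families of functions $h$.

\begin{lemma}\label{lem:app}
Let $\rho=1$, $T\lesssim1$ and $\alpha\le1/2$.

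\emph{(a)} For $s\ge0$ let $\gamma_s(p)=(e^{\beta(p^2+s)}-1)^{-1}$. Then $\check\gamma_s$ is positive and decreasing in $s$, and
\[
\check\gamma_s(x)\lesssim T^{3/2},\qquad\Big|\check\gamma_s(x)-\frac{Te^{-\sqrt s|x|}}{4\pi|x|}\Big|\lesssim|x|^{-3}.
\]

\emph{(b)} We have $\EX\lesssim\alpha T^2|\ln\alpha|$. If $T\to\Tc$ and $\alpha\to0$, then
\[
\EX=\frac{\alpha T^2}{8\pi}\ln\frac1{\max\{|\mu|^{1/2},\alpha^{1/3}\}}+O(\alpha).
\]

\emph{(c)} We have $\Phi_\omega(\varepsilon)\le\frac T2\ln(1+\omega^2/\varepsilon^2)$ for every $\omega\geq0$, and $|\EB|\lesssim(T+\omega)\omega^{3/2}$. If $\omega\le T$, then
\[
\EB=\frac{T\omega^{3/2}}{6\sqrt2\,\pi}+O(\omega^2T^{1/2}).
\]
\end{lemma}

\begin{proof}
(a) We have $\check\gamma_s(x)=\sum_{n\ge1}(4\pi\beta n)^{-3/2}\exp(-\beta ns-x^2/(4\beta n))$. This gives all claims but the last. As a function of $n\in(0,\infty)$, the summand first increases and then decreases, and its maximum is $\lesssim|x|^{-3}$. The sum therefore differs by $O(|x|^{-3})$ from the integral over $n$, which equals $Te^{-\sqrt s|x|}/(4\pi|x|)$.

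(b) By (a), $\cgth(x)\lesssim T/(\beta^{1/2}+|x|)$, which gives the first claim. If $T\to\Tc$, then $\mu\to0$, and (a) gives
\[
\EX=\frac{\alpha T^2}{8\pi}\int_1^{(\alpha T)^{-1/3}}e^{-2|\mu|^{1/2}r}\,\frac{\mathrm{d}r}r+O(\alpha).
\]
This implies the second claim.

(c) Since $(1-e^{-t})/t$ decreases, the first term in \eqref{eq:Phi} lies between $0$ and $\frac T2\ln(1+\omega^2/\varepsilon^2)$. The second lies between $-\min\{\omega^2/\varepsilon,\omega^4/\varepsilon^3\}$ and $0$. This proves the two bounds. For $\omega\le T$, the difference $\Phi_\omega(\varepsilon)-\frac T2\ln(1+\omega^2/\varepsilon^2)$ is $O(\omega^2/\varepsilon)$ by \eqref{eq:mats}. For $\varepsilon\ge T$ it is $O(T\omega^2/\varepsilon^2)$ by the bounds just stated. Its integral at $\varepsilon=p^2$ is therefore $O(\omega^2T^{1/2})$. Finally, $\frac T2\int_p\ln(1+\omega^2/|p|^4)=T\omega^{3/2}/(6\sqrt2\pi)$.
\end{proof}

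\medskip
\noindent\textit{Misprint.} The relation sign in Eq.~\eqref{eq:Ysum} should read $\le$.

\end{document}
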